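\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=2.6em}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\HH}{\operatorname{HH}}
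\newcommand{\THH}{\operatorname{THH}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Sdim}{\operatorname{Sdim}}
\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\renewcommand{\H}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\Se}{\mathsf S}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}

\title[Faithful hearts and Serre dimension]
{Faithful hearts and Serre dimension in smooth proper categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 18G80; Secondary 14F08, 16E40, 18E40}
\keywords{Realization functor, bounded $t$-structure, HRS tilt, Calabi--Yau category, Serre dimension, Hochschild homology.}

\begin{document}
\begin{abstract}
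We prove that the realization functor of every bounded $t$-structure on a
smooth proper Calabi--Yau dg category in characteristic zero is an
equivalence. This includes smooth projective varieties with trivial
canonical bundle, in every dimension and with no finiteness condition on
the heart. For an arbitrary smooth proper category, we attach to a heart
a defect $\delta$, which vanishes exactly when the realization functor is
an equivalence, and the largest integer $a$ such that the Serre functor
moves the aisle into its $a$th shift. We show that $\delta+a$ lies
between zero and the upper Serre dimension. The upper bound comes from a
degree estimate for tensor powers of bimodules that need not be perfect.
We construct hearts of arbitrary defect that attain both bounds.
\end{abstract}
\maketitle

\section{Introduction}
The heart $\H$ of a bounded $t$-structure on an algebraic triangulated
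category $\C$ comes with a realization functor $\Db(\H)\to\C$
\cite{BBD,Be}. The heart is called \emph{faithful} if this functor is an
equivalence. For Happel--Reiten--Smal{\o} tilts \cite{HRS}, a criterion
for faithfulness is given in \cite{CHZ}. Over a finite-dimensional
algebra, Han and He encode its failure in a square-zero ideal and show
that finitely many alternating tilts remove it \cite{HH}.

Suppose that $\C$ has a Serre functor $\Se$. Stanley and van Roosmalen
prove that the aisle of a faithful heart is closed under $\Se$, and ask
for which categories the converse holds \cite[Question~1.1]{SR}. They
establish the converse for finite-dimensional hereditary algebras; see
\cite{LVY} for silting $t$-structures and \cite{HHS} for torsion pairs.
If $\Se\simeq[n]$ with $n\ge0$, then every aisle is closed under $\Se$,
and the question becomes whether \emph{every} bounded heart is faithful.
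Li, Pertusi and Zhao prove faithfulness for certain hearts of stability
conditions of homological dimension at most two, using a supply of stable
objects of small slope \cite{LPZ}. Their result applies to the Kuznetsov
components of cubic fourfolds, Gushel--Mukai varieties and quartic double
solids. Cubic threefolds are treated in \cite[Proposition~6.9]{LLPZ}.

In this paper we answer the question for all smooth proper Calabi--Yau
categories in characteristic zero. There is no restriction on the
dimension, and the heart need not be noetherian or carry a stability
condition.

\begin{thmx}\label{thm:A}
Let $\C$ be a smooth proper triangulated dg category over a field of
characteristic zero, with $\Se\simeq[n]$ for some $n$. For the heart $\H$
of every bounded $t$-structure on $\C$, the realization functor
$\Db(\H)\to\C$ is an equivalence. In particular, this holds for
$\C=\Db(\coh X)$ when $X$ is a smooth projective variety with trivial
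canonical bundle.
\end{thmx}

Thus the heart of any Bridgeland stability condition on a K3 surface, an
abelian variety or a Calabi--Yau threefold determines the derived
category. Every torsion pair in such a heart induces a derived
equivalence, so the alternating tilts of \cite{HH} are equivalences from
the first step.

Theorem~\ref{thm:A} is a special case of an inequality that holds without
any condition on $\Se$. The \emph{defect} $\delta(\H)$ is the least
$m\ge0$ such that every object of $\C^{\ge0}$ admits a morphism to an
object of $\C^{\le m}$ which is a monomorphism on zeroth cohomology. It
vanishes if and only if $\H$ is faithful. The \emph{Serre shift} is
\[
a(\H)=\max\{j\in\ZZ:\Se(\C^{\le0})\subseteq\C^{\le-j}\}.
\]
The condition of Stanley and van Roosmalen reads $a(\H)\ge0$. Write
$\Sdim\C$ for the upper Serre dimension of Elagin and Lunts \cite{EL}.

\begin{thmx}\label{thm:B}
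Let $\C\ne0$ be a smooth proper triangulated dg category over a field of
characteristic zero. For the heart $\H$ of every bounded $t$-structure,
the numbers $\delta(\H)$ and $a(\H)$ are finite, and
\[
0\le\delta(\H)+a(\H)\le\Sdim\C.
\]
In particular, $\H$ is faithful if $a(\H)>\Sdim\C-1$.
\end{thmx}

The Serre functor therefore determines the defect up to an error that
depends only on $\C$. The theorem applies to every finite-dimensional
algebra of finite global dimension and to every smooth projective variety
$X$ in characteristic zero. It shows that a bounded heart in
$\Db(\coh X)$ is faithful whenever its aisle is closed under
$-\otimes\omega_X$. It also gives faithfulness for all Serre-invariant
stability conditions on smooth proper fractional Calabi--Yau categories.
Both bounds are attained by hearts of arbitrary defect.

To prove the upper bound, write $\C=\per A$ and truncate the diagonal
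bimodule $A$ in a $t$-structure induced by $\H$. Composing the truncation
with $\Se^{-1}$ gives a bimodule whose tensor powers move to higher
degrees at rate at least $\delta(\H)+a(\H)$. The following result limits
this rate. Here $\inf$ and $\sup$ denote the extreme degrees of
cohomology, and tensor powers are taken over $A$.

\begin{thmx}\label{thm:C}
Let $A$ be a smooth proper dg algebra over a field of characteristic
zero. There is a constant $w$, depending only on $A$, with the following
property. Let $K$ be a perfect bimodule and let $Q$ be any bimodule with
$\inf Q>-\infty$. If some morphism $K\to Q$ induces a nonzero map on
Hochschild homology, then
\[
\inf Q^{\otimes r}\le\sup K^{\otimes r}+6w\qquad(r\ge1).
\]
\end{thmx}

The proof uses the noncommutative Smith theory of Lipshitz and Treumann
\cite{LT}, in the form proved by Lawson \cite{La}. As in the proofs of
noncommutative Hodge degeneration in \cite{KKM,Ma}, we reduce modulo a
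large prime and lift to the sphere spectrum. The closest earlier argument
is that of Brav, Gao and Wang \cite{BGW}. They prove that endomorphisms of
negative degree have zero Hochschild trace by showing that a
$C_p$-equivariant map vanishes for degree reasons. For perfect $Q$,
Theorem~\ref{thm:C} can be proved by a similar comparison of degrees.

The difficulty is that the truncation of the diagonal has no reason to be
perfect, so we cannot reduce it modulo $p$. We replace it by a finite
chain of perfect bimodules, whose individual tensor powers satisfy no
useful bound. The main new step is to show that such a chain, of length
independent of $p$, is equivariantly zero on $p$th cyclic tensor powers.
This rests on the topology of packings of a $p$-cycle by intervals. We do
not know whether Theorems~\ref{thm:A}--\ref{thm:C} hold in positive
characteristic.

Section~\ref{sec:prelim} fixes notation and proves two degree estimates.
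Section~\ref{sec:defect} relates the defect to the diagonal bimodule and
proves the lower bound. Section~\ref{sec:cyclic} contains the vanishing
result in characteristic $p$, and Section~\ref{sec:zero} deduces
Theorem~\ref{thm:C}. Section~\ref{sec:main} proves
Theorems~\ref{thm:A} and~\ref{thm:B} and their consequences. Finally,
Section~\ref{sec:examples} constructs hearts of arbitrary defect.

\section{Bimodules and Serre dimension}\label{sec:prelim}
Throughout, $k$ is a field of characteristic zero. Complexes are graded
cohomologically, modules are right modules, and tensor products are
derived unless stated otherwise. Filtered colimits and pushouts in a
derived category are formed in the underlying stable $\infty$-category.
For a complex or dg module $M$, put
\[
\inf M=\inf\{i:H^i(M)\ne0\},\qquad \sup M=\sup\{i:H^i(M)\ne0\}.
\]

In this section $A$ is a dg algebra over an arbitrary field $F$. Put
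$A^{\mathrm e}=A^{\mathrm{op}}\otimes_FA$ and $D=\Hom_F(-,F)$. We assume
that $A$ is \emph{smooth} and \emph{proper}: it is perfect over
$A^{\mathrm e}$ and over $F$. By a smooth proper triangulated dg category
we mean the category $\per A$ of perfect modules over such an algebra.
Examples are $\Db(\coh X)$ for a smooth projective variety $X$, and its
admissible subcategories.

For a bimodule $M$, write
\[
\Phi_M=-\otimes_AM,\qquad
M^{\otimes r}=M\otimes_A\cdots\otimes_AM,\qquad
\HH(A;M)=M\otimes_{A^{\mathrm e}}A.
\]
Perfect bimodules have finite-dimensional total cohomology and are closed
under $\otimes_A$. The functor $\Se=\Phi_{DA}$ is the Serre functor of
$\per A$. Its inverse is $\Phi_{A^!}$, where
$A^!=\RHom_{A^{\mathrm e}}(A,A^{\mathrm e})$ is a perfect bimodule
\cite{Sh}. Smoothness gives an isomorphism, natural in the arbitrary
bimodule $M$,
\begin{equation}\label{eq:duality}
\HH(A;A^!\otimes_AM)\simeq\RHom_{A^{\mathrm e}}(A,M).
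\end{equation}
By Serre duality, $D\RHom_A(A,\Se^{-r}A)\simeq\RHom_A(A,\Se^{r+1}A)$.
Hence the upper Serre dimension \cite[Definition~5.3]{EL} has the two
expressions
\begin{equation}\label{eq:sdim}
\Sdim\per A=\limsup_{r\to\infty}\frac{-\inf(DA)^{\otimes r}}r
=\limsup_{r\to\infty}\frac{\sup(A^!)^{\otimes r}}r.
\end{equation}

\begin{definition}
The algebra $A$ has \emph{width at most $w$} if $H^i(A)=0$ for $|i|>w$
and the bimodule $A$ is obtained from the bimodules $(A\otimes_FA)[j]$,
$|j|\le w$, by finitely many extensions and passages to direct summands.
\end{definition}

Every smooth proper algebra has finite width. Fix $w$ such that $A$ has
width at most $w$. We write
$\langle M_1,\ldots,M_t\rangle=\HH(A;M_1\otimes_A\cdots\otimes_AM_t)$
for the cyclic tensor product.

\begin{lemma}\label{lem:degrees}
For bimodules $M_1,\ldots,M_t$ with bounded cohomology,
\[
\inf\langle M_1,\ldots,M_t\rangle\ge\sum_i(\inf M_i-w),\qquad
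\sup\langle M_1,\ldots,M_t\rangle\le\sum_i(\sup M_i+w).
\]
\end{lemma}
\begin{proof}
We have $\langle M_1,\ldots,M_t\rangle\simeq\langle M_1,A,\ldots,M_t,A\rangle$.
Replacing each inserted copy of $A$ by $A\otimes_FA$ gives
$M_1\otimes_F\cdots\otimes_FM_t$. The cyclic tensor product is exact in
each variable, so it is obtained from the complexes
$(M_1\otimes_F\cdots\otimes_FM_t)[j]$, $|j|\le tw$, by extensions and
direct summands.
\end{proof}

The next argument follows \cite[Proposition~2.2.4]{BV}.

\begin{lemma}\label{lem:approx}
Let $M$ be any bimodule with $\inf M\ge v$. Every morphism from a perfect
bimodule to $M$ factors through a perfect bimodule $L$ with
$\inf L\ge v-4w$.
\end{lemma}
\begin{proof}
Fix $v$, and let $\mathcal X$ be the class of bimodules having this
factorization property. It is closed under direct summands. By
compactness, it contains every direct sum of bimodules
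$(A\otimes_FA)[-i]$ with $i\ge v-2w$.

Consider a triangle $M'\to M''\to M'''$ with $M',M'''\in\mathcal X$, and a
morphism $g:K\to M''$ with $K$ perfect. Factor $K\to M'''$ through a
perfect $L'''$ satisfying the bound. The fiber $K'$ of $K\to L'''$ is
perfect and maps compatibly to $M'$. Factor $K'\to M'$ through a perfect
$L'$ satisfying the bound. Then $g$ factors through the pushout of
$K\leftarrow K'\to L'$, which is an extension of $L'''$ by $L'$. Thus
$\mathcal X$ is closed under extensions.

Finally, $M\simeq A\otimes_AM\otimes_AA$ is obtained by extensions and
direct summands from the bimodules $(A\otimes_FM\otimes_FA)[j]$,
$|j|\le2w$. Each of these is a direct sum of the kind considered above.
Hence $M\in\mathcal X$.
\end{proof}

\section{The defect of a heart}\label{sec:defect}
We introduce the defect and produce a bimodule that detects it. For a
bounded $t$-structure $(\C^{\le0},\C^{\ge0})$ with heart $\H$, write
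$H^i_\H$ for the cohomology functors.

\subsection{Defect and faithfulness}
Let $\C$ be an algebraic triangulated category. We use the effaceability
criterion of \cite[Proposition~3.1.16]{BBD} and \cite[Lemma~1.4]{Be}: a
realization functor for $\H$ is an equivalence if and only if, for all
$X,Y\in\H$, $i>0$ and $\xi:X\to Y[i]$, there is a monomorphism
$g:Y\to Y'$ in $\H$ with $g[i]\xi=0$. In particular, faithfulness does not
depend on the choice of a realization functor.

\begin{definition}
The \emph{defect} $\delta(\H)$ is the infimum of the integers $m\ge0$ with
the following property: every $Y\in\C^{\ge0}$ admits a morphism
$g:Y\to Y'$ such that $Y'\in\C^{\le m}$ and $H^0_\H(g)$ is a monomorphism.
\end{definition}

\begin{proposition}\label{prop:faithful}
The heart $\H$ is faithful if and only if $\delta(\H)=0$.
\end{proposition}
\begin{proof}
If $\H$ is faithful, an object of $\C^{\ge0}$ is represented by a complex
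$Y^0\to Y^1\to\cdots$ over $\H$. Its projection to $Y^0$ is a monomorphism
on $H^0_\H$.

Conversely, suppose that $\delta(\H)=0$, and complete $\xi:X\to Y[i]$ to a
triangle $X[-i]\to Y\to Z\to X[1-i]$. Since $i>0$, we have $Z\in\C^{\ge0}$,
and $Y\to H^0_\H(Z)$ is a monomorphism. Choose $Z\to Z'$ with
$Z'\in\C^{\le0}$ that is a monomorphism on $H^0_\H$. The composite
$Y\to Z\to Z'\to H^0_\H(Z')$ is a monomorphism in $\H$ and kills $\xi$.
\end{proof}

\subsection{Truncating the diagonal}
From now on in this section, $\C=\per A\ne0$ for a smooth proper dg
$k$-algebra $A$. The $t$-structure extends to $\D=\mathrm D(A)$, with
$\D^{\le0}$ and $\D^{\ge0}$ consisting of the filtered colimits of objects
of $\C^{\le0}$ and $\C^{\ge0}$. Both classes are closed under filtered
colimits, $H^0_\H$ commutes with filtered colimits, and these are exact in
the heart of $\D$; see \cite[Lemma~C.2.4.3]{Lu} and
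\cite[Proposition~2.13]{AGH}. Choose $c$ with
$A\in\C^{\ge-c}\cap\C^{\le c}$. Since $H^i(Z)=\Hom(A[-i],Z)$, we have
\begin{equation}\label{eq:compare}
Z\in\D^{\ge j}\quad\Longrightarrow\quad\inf Z\ge j-c.
\end{equation}

For $X\in\C$, put $X^\vee=\RHom_A(X,A)$. For $X,Y\in\C$, $Z\in\D$ and any
bimodule $M$, there are isomorphisms
\begin{equation}\label{eq:external}
\Phi_{X^\vee\otimes_kY}(Z)\simeq\RHom_A(X,Z)\otimes_kY,\qquad
\RHom_{A^{\mathrm e}}(X^\vee\otimes_kY,M)\simeq\RHom_A(Y,\Phi_MX).
\end{equation}
Let $\E^{\le0}\subseteq\mathrm D(A^{\mathrm e})$ be the closure of the
bimodules $X^\vee\otimes_kY$, $X,Y\in\H$, under coproducts, extensions and
$[1]$. It is the aisle of a $t$-structure $(\E^{\le0},\E^{\ge0})$
\cite[Theorem~A.1]{AJS}. By \eqref{eq:external}, a bimodule
$M\in\E^{\ge m}$ satisfies $\Phi_M(\H)\subseteq\D^{\ge m}$. Taking shifts,
extensions and filtered colimits gives
\begin{equation}\label{eq:leftexact}
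M\in\E^{\ge m}\quad\Longrightarrow\quad\Phi_M(\D^{\ge0})\subseteq\D^{\ge m}.
\end{equation}

The object $I$ in the next proof plays the role of a derived injective in
the sense of \cite{GLV}.

\begin{lemma}\label{lem:diagonal}
If $m\ge0$ and the diagonal bimodule $A$ belongs to $\E^{\le m}$, then
$\delta(\H)\le m$.
\end{lemma}
\begin{proof}
Let $Y\in\C^{\ge0}$ and put $I_0=Y$. Define $I_{t+1}$ by a triangle
\[
\bigoplus X[-i]\longrightarrow I_t\longrightarrow I_{t+1}
\longrightarrow\bigoplus X[1-i],
\]
where the sum runs over all morphisms $X[-i]\to I_t$ with $i>0$ and $X$ in
a skeleton of $\H$. The first term lies in $\D^{\ge1}$. By induction,
$I_{t+1}\in\D^{\ge0}$ and $H^0_\H(I_t)\to H^0_\H(I_{t+1})$ is a
monomorphism. Hence the colimit $I$ lies in $\D^{\ge0}$, and
$H^0_\H(Y)\to H^0_\H(I)$ is a monomorphism. By compactness,
$\RHom_A(X,I)$ is concentrated in degree zero for every $X\in\H$.

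By \eqref{eq:external}, each generator $M$ of $\E^{\le0}$ satisfies
$\Phi_M(I)\in\D^{\le0}$. This condition is preserved by coproducts,
extensions and $[1]$. Therefore $I=\Phi_A(I)\in\D^{\le m}$. Since $Y$ is
compact, $Y\to I$ factors through an object $Y'\in\C^{\le m}$, and
$Y\to Y'$ is a monomorphism on $H^0_\H$.
\end{proof}

\begin{proposition}\label{prop:witness}
The defect $\delta=\delta(\H)$ is finite. There is a nonzero morphism of
bimodules $f:A\to M$ with $\Phi_M(\D^{\ge0})\subseteq\D^{\ge\delta}$.
\end{proposition}
\begin{proof}
Since the $t$-structure on $\C$ is bounded, the free bimodule
$A^\vee\otimes_kA$ belongs to the thick subcategory $\bigcup_m\E^{\le m}$.
By smoothness, so does the diagonal. Lemma~\ref{lem:diagonal} gives
$\delta<\infty$.

If $\delta=0$, take the identity of $A$. If $\delta>0$, then
$A\notin\E^{\le\delta-1}$ by Lemma~\ref{lem:diagonal}. Hence the
truncation morphism $A\to M=\tau^{\ge\delta}A$ for
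$(\E^{\le0},\E^{\ge0})$ is nonzero. Now apply \eqref{eq:leftexact}.
\end{proof}

Since $\Hom(\Se X,Y)=\Hom(X,\Se^{-1}Y)$, for every integer $j$ we have
\begin{equation}\label{eq:shift}
\Se(\C^{\le0})\subseteq\C^{\le-j}\quad\Longleftrightarrow\quad
\Se^{-1}(\C^{\ge0})\subseteq\C^{\ge j}.
\end{equation}
The case $\delta(\H)=0$ of the following statement is the necessary
condition of \cite{SR}.

\begin{proposition}\label{prop:lower}
There is a largest integer $j=a(\H)$ satisfying \eqref{eq:shift}, and
$\delta(\H)+a(\H)\ge0$.
\end{proposition}
\begin{proof}
Put $\delta=\delta(\H)$. Let $0\ne Y\in\C^{\ge0}$, and let $i$ be the
lowest degree with $H^i_\H(\Se^{-1}Y)\ne0$. By the definition of $\delta$,
there is a nonzero morphism $\Se^{-1}Y\to Y'$ with
$Y'\in\C^{\le i+\delta}$. Serre duality gives $\Hom(Y',Y)\ne0$, so
$i+\delta\ge0$. Thus \eqref{eq:shift} holds for $j=-\delta$. It fails for
$j>i$, so there is a largest $j$ for which it holds.
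\end{proof}

\section{Cyclic tensor powers in characteristic \texorpdfstring{$p$}{p}}\label{sec:cyclic}
We isolate the finite data that a counterexample to Theorem~\ref{thm:C}
would provide. Fix integers $w,b\ge0$, $r\ge1$ and $u$, and put
\begin{equation}\label{eq:constants}
\lambda=\frac{u+w}r,\qquad \gamma=\lceil|\lambda|\rceil+b+w+1,\qquad
s=12r^2\gamma^2.
\end{equation}

\begin{definition}\label{def:system}
A \emph{system} over a field $F$ consists of a smooth proper dg
$F$-algebra $A$ of width at most $w$ and morphisms of perfect bimodules
\[
K_0\xrightarrow{\ \phi_0\ }K_1\xrightarrow{\ \phi_1\ }\cdots
\xrightarrow{\ \phi_{s-1}\ }K_s
\]
satisfying the following conditions.
\begin{enumerate}
\item One has $\sup K_0\le b$, $\sup K_0^{\otimes r}\le u$, and
$\inf K_i\ge-b$ for all $i$.
\item Each $\phi_i^{\otimes r}:K_i^{\otimes r}\to K_{i+1}^{\otimes r}$
factors through a perfect bimodule $L_i$ with $\inf L_i>u+2w$.
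\end{enumerate}
The system is \emph{essential} if $\HH(A;K_0)\to\HH(A;K_s)$ is nonzero.
\end{definition}

Let $p$ be a prime and let $C_p$ be the cyclic group of order $p$. Tensor
products over $A$ of semifree bimodules are semifree, so their underived
cyclic tensor product computes the derived one. For a semifree bimodule
$K$, let
\[
P(K)=\langle K,\ldots,K\rangle\qquad(p\text{ factors})
\]
be the underived cyclic tensor power. The group $C_p$ acts by rotation,
with Koszul signs. The construction preserves quasi-isomorphisms and
therefore defines a nonadditive functor
$P:\mathrm D(A^{\mathrm e})\to\mathrm D(FC_p)$. Our aim is to show that
$P(K_0)\to P(K_s)$ is zero for every system over $\Fp$ when $p$ is large.

\subsection{Packings of a cycle}
Let $p>r$. A \emph{block} is a set of $r$ consecutive elements of
$\ZZ/p$, and a \emph{packing} is a set $\Pi$ of pairwise disjoint blocks.
An element of $\ZZ/p$ is \emph{uncovered} if it lies in no block of $\Pi$.
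For $e\ge r$, let $Z_e$ be the set of packings with at most $e$ uncovered
elements, ordered by inclusion. It is a nonempty finite poset on which
$C_p$ acts by rotation. We identify it with its order complex and write
$C^*(Z_e)$ for its simplicial cochains with coefficients in $\Fp$.

\begin{lemma}\label{lem:sweep}
The inclusion $Z_e\to Z_{e+3r}$ is null-homotopic, without regard to the
group action.
\end{lemma}
\begin{proof}
Identify $\ZZ/p$ with $\{1,\ldots,p\}$. Put $q=\lfloor p/r\rfloor$ and
$B_j=\{(j-1)r+1,\ldots,jr\}$ for $1\le j\le q$. For a packing $\Pi$ and
$0\le j\le q$, let $\Pi_{>j}$ consist of its blocks
$\{x+1,\ldots,x+r\}$ with $jr\le x\le p-r$. Define order-preserving maps
\[
f_j(\Pi)=\{B_1,\ldots,B_j\}\cup\Pi_{>j}\quad(0\le j\le q),\qquad
g_j(\Pi)=f_{j+1}(\Pi)\setminus\{B_{j+1}\}\quad(0\le j<q).
\]
An element uncovered by $f_j(\Pi)$ is either uncovered by $\Pi$ or lies in
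a block of $\Pi$ crossing one of the two ends of the interval
$\{jr+1,\ldots,p\}$. There are at most two such blocks. Thus $f_j$ maps
$Z_e$ to $Z_{e+2r}$, and $g_j$ maps $Z_e$ to $Z_{e+3r}$. We have
\[
\Pi\supseteq f_0(\Pi)\supseteq g_0(\Pi)\subseteq f_1(\Pi)\supseteq
g_1(\Pi)\subseteq\cdots\subseteq f_q(\Pi)=\{B_1,\ldots,B_q\}.
\]
Comparable order-preserving maps are homotopic, and $f_q$ is constant.
\end{proof}

\begin{lemma}\label{lem:ghost}
Let $t\ge0$, and let $J$ be the fiber of the unit $\Fp\to C^*(Z_{r+3rt})$
in $\mathrm D(\Fp C_p)$. The morphism $J\to\Fp$ factors through an object
$N\in\mathrm D(\Fp C_p)$ with $\inf N\ge t$.
\end{lemma}
\begin{proof}
Let $J_j$ be the fiber of $\Fp\to C^*(Z_{r+3rj})$. Restriction of cochains
gives morphisms
\[
J=J_t\longrightarrow J_{t-1}\longrightarrow\cdots\longrightarrow J_0
\longrightarrow\Fp.
\]
The cohomology of $J_j$ is the reduced cohomology of $Z_{r+3rj}$, shifted
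up by one. By Lemma~\ref{lem:sweep}, each $J_{j+1}\to J_j$ is zero on
cohomology.

We claim that $J_j\to\Fp$ factors through the standard truncation
$J_j\to\tau^{\ge j}J_j$. This is clear for $j=0$. A morphism
$\tau^{\le j}J_{j+1}\to\tau^{\ge j}J_j$ is determined by its effect on
$H^j$. Hence $J_{j+1}\to\tau^{\ge j}J_j$ vanishes on $\tau^{\le j}J_{j+1}$
and factors through $\tau^{\ge j+1}J_{j+1}$. The claim follows by
induction, and we take $N=\tau^{\ge t}J_t$.
\end{proof}

\subsection{Equivariant vanishing}
Condition (ii) of Definition~\ref{def:system} can be applied to
$P(K_i)$ along any packing. A single packing breaks the cyclic symmetry,
so we use all packings in $Z_e$ together.

\begin{lemma}\label{lem:factor}
Consider a system over $\Fp$, with $p>r$, and let $e\ge r$. For
$0\le i<s$, the composite
\[
P(K_i)\longrightarrow P(K_{i+1})\longrightarrow
C^*(Z_e)\otimes_{\Fp}P(K_{i+1})
\]
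factors in $\mathrm D(\Fp C_p)$ through an object $W$ with
$\inf W\ge\lambda p+p/r-e\gamma$.
\end{lemma}
\begin{proof}
Choose semifree models for $K_i,K_{i+1},L_i$ and chain maps representing
$\phi_i$ and the factorization
\[
K_i^{\otimes r}\xrightarrow{\ \alpha\ }L_i\xrightarrow{\ \beta\ }
K_{i+1}^{\otimes r}.
\]
After replacing $L_i$ by the mapping cylinder of $\alpha$, we may assume
that $\beta\alpha=\phi_i^{\otimes r}$ as chain maps.

For a packing $\Pi$, let $P_\Pi$ be the underived cyclic tensor product
having one factor $L_i$ for each block and one factor $K_i$ for each
uncovered element, in the cyclic order of $\ZZ/p$. Thus
$P_\varnothing=P(K_i)$. For $\Pi\subseteq\Pi'$, applying $\alpha$ on the
new blocks gives a chain map $P_\Pi\to P_{\Pi'}$. Since the blocks are
disjoint, these maps make $\Pi\mapsto P_\Pi$ a functor. Applying $\beta$
on the blocks and $\phi_i$ on the uncovered elements gives maps
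$P_\Pi\to P(K_{i+1})$. They are compatible with inclusions because
$\beta\alpha=\phi_i^{\otimes r}$. Rotation gives isomorphisms
$P_\Pi\to P_{\Pi+1}$ whose $p$-fold composite is the identity, and these
commute with all the maps just defined.

Let $W$ be the homotopy limit of this functor over $Z_e$. Explicitly, it
is the total complex of the bounded double complex whose $j$th column is
\[
\bigoplus_{\Pi_0\subsetneq\cdots\subsetneq\Pi_j\text{ in }Z_e}P_{\Pi_j}
\qquad(j\ge0),
\]
with the alternating sum of coface maps as horizontal differential. It is
a complex of $\Fp C_p$-modules. For a constant functor with value $V$, the
same construction gives $C^*(Z_e)\otimes V$. Hence the maps
$P(K_i)\to P_\Pi\to P(K_{i+1})$ induce the required equivariant
factorization.

If $\Pi$ has $e'\le e$ uncovered elements, then it has $(p-e')/r$ blocks.
Since $\inf L_i-w\ge u+w+1=r\lambda+1$, Lemma~\ref{lem:degrees} gives
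\[
\inf P_\Pi\ge(p-e')\Bigl(\lambda+\frac1r\Bigr)-e'(b+w)
\ge\lambda p+\frac pr-e\gamma.
\]
The complex $W$ is a finite extension of complexes $P_\Pi[-j]$ with
$j\ge0$, so it satisfies the same bound.
\end{proof}

\begin{proposition}\label{prop:vanishing}
For every prime $p>6r^2\gamma$ and every system over $\Fp$, the morphism
$P(K_0)\to P(K_s)$ is zero in $\mathrm D(\Fp C_p)$.
\end{proposition}
\begin{proof}
Put $V_i=P(K_i)$ and $h=\lambda p+r\gamma$. Write $p=qr+\rho$ with
$0\le\rho<r$. The complex $V_0$ is the cyclic tensor product of $q$ copies
of $K_0^{\otimes r}$ and $\rho$ copies of $K_0$. Lemma~\ref{lem:degrees}
gives
\[
\sup V_0\le\lambda(p-\rho)+\rho(b+w)\le h,\qquad \inf V_s\ge-(b+w)p.
\]
In particular, every morphism in $\mathrm D(\Fp C_p)$ from $V_0$ to an
object with $\inf>h$ is zero.

Set $t=\lfloor p/(6r^2\gamma)\rfloor\ge1$ and $e=r+3rt$. Since
$2+3t<6t\le p/(r^2\gamma)$, we have $p/r-e\gamma>r\gamma$. Thus the
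objects $W$ in Lemma~\ref{lem:factor} satisfy $\inf W>h$. Take
$J\to N\xrightarrow{\varepsilon}\Fp$ as in Lemma~\ref{lem:ghost}. In the
rest of the proof, tensor products are over $\Fp$, with the diagonal
action.

We show by induction that $V_0\to V_i$ factors through
\[
\varepsilon^{\otimes i}\otimes1:N^{\otimes i}\otimes V_i\longrightarrow V_i.
\]
The case $i=0$ is clear. Given a lift for $i<s$, the composite
\[
V_0\longrightarrow N^{\otimes i}\otimes V_i\longrightarrow
N^{\otimes i}\otimes V_{i+1}\longrightarrow
N^{\otimes i}\otimes C^*(Z_e)\otimes V_{i+1}
\]
factors through $N^{\otimes i}\otimes W$. Since
$\inf(N^{\otimes i}\otimes W)>h$, it is zero. Therefore
$V_0\to N^{\otimes i}\otimes V_{i+1}$ lifts to
$N^{\otimes i}\otimes J\otimes V_{i+1}$. Composing with $J\to N$ gives the
lift for $i+1$.

Finally, $t\ge p/(12r^2\gamma)$, so $st\ge\gamma p$ by
\eqref{eq:constants}. It follows that
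\[
\inf(N^{\otimes s}\otimes V_s)\ge\gamma p-(b+w)p\ge(|\lambda|+1)p>h.
\]
Thus the lift $V_0\to N^{\otimes s}\otimes V_s$ is zero, and so is
$V_0\to V_s$.
\end{proof}

\section{Tensor powers in characteristic zero}\label{sec:zero}
We show that essential systems do not exist in characteristic zero and
deduce Theorem~\ref{thm:C}.

\subsection{Reduction modulo a prime}
We identify commutative rings with their Eilenberg--Mac Lane spectra, and
dg algebras and dg modules with the corresponding algebra and module
spectra; see \cite[Section~2]{La}. Write $\mathbb S$ for the sphere
spectrum, $\THH$ for Hochschild homology over $\mathbb S$, and
$(-)^{tC_p}$ for the Tate construction. We use two known results.

\begin{theorem}[{To\"en \cite{To}; for ring spectra, \cite[Proposition~1.3 and Theorem~3.2]{KKM}}]\label{thm:toen}
Let $E$ be a filtered colimit of commutative ring spectra $R_j$. Every
smooth proper $E$-algebra is the base change of a smooth proper
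$R_j$-algebra for some $j$. For any $R_j$-algebra $B$, the category
$\per(B\otimes_{R_j}E)$ is the filtered colimit of the categories
$\per(B\otimes_{R_j}R_{j'})$.
\end{theorem}

\begin{theorem}[{Lawson \cite[Theorem~1.3]{La}}]\label{thm:lawson}
Let $A$ be a smooth dg $\Fp$-algebra and let $K$ be a bimodule with
finite-dimensional total cohomology. There is an equivalence, natural in
$K$,
\[
\Fp^{tC_p}\otimes_{\THH(\Fp)}\THH(A;K)\xrightarrow{\ \sim\ }P(K)^{tC_p}.
\]
\end{theorem}

In \cite{La}, the complex $\HH(A;K^{\otimes p})$ is computed by inserting a
bar resolution between each pair of adjacent factors, and $C_p$ acts by
rotation. For semifree $K$, the augmentation of the bar resolutions is a
natural equivariant quasi-isomorphism to our complex $P(K)$.

\begin{lemma}\label{lem:descent}
Let a field $E$ be a filtered colimit of commutative ring spectra $R_j$.
Every essential system over $E$ is the base change of a smooth proper
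algebra $\mathbf A$ over some $R=R_j$, with morphisms
$\mathbf K_0\to\cdots\to\mathbf K_s$ of perfect bimodules, such that the
following hold.
\begin{enumerate}
\item For some $d\in\ZZ$, the identity of $R[d]$ factors as
\[
R[d]\longrightarrow\HH^R(\mathbf A;\mathbf K_0)\longrightarrow
\HH^R(\mathbf A;\mathbf K_s)\longrightarrow R[d].
\]
\item Base change along any morphism from $R$ to a field gives an
essential system.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:toen}, the algebra $A$ descends to some $R_j$. After
increasing $j$, so does any finite collection of perfect modules over
$A^{\mathrm e}$ or $E$, morphisms between them, and equalities of
composites. We apply this to the following data:
\begin{itemize}
\item the bimodules $K_i,L_i$, the morphisms $\phi_i$, and the
factorizations of $\phi_i^{\otimes r}$;
\item the finitely many triangles and retractions that build the diagonal
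from the $(A\otimes_EA)[l]$, $|l|\le w$;
\item isomorphisms of the complexes $A$, $K_i$, $L_i$ and
$K_0^{\otimes r}$ with finite sums of shifts of $E$;
\item a factorization of the identity of some $E[d]$ through
$\HH(A;K_0)\to\HH(A;K_s)$, which exists because the system is essential.
\end{itemize}
The last item gives (i). Tensor powers and Hochschild homology commute
with base change, and the third item shows that base change to a field
preserves all the degree bounds. This gives (ii).
\end{proof}

\begin{proposition}\label{prop:nosystem}
There is no essential system over a field of characteristic zero.
\end{proposition}
\begin{proof}
Suppose that one exists over $k$. Apply Lemma~\ref{lem:descent} to the
finitely generated $\QQ$-subalgebras of $k$, and pass to the residue field
at a maximal ideal. We obtain an essential system over a number field
$k'$. Since $k'/\QQ$ is finite and separable,
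$A^{\mathrm{op}}\otimes_{k'}A$ is a direct factor of
$A^{\mathrm{op}}\otimes_\QQ A$. Restriction of scalars to $\QQ$ therefore
preserves smoothness, properness, the bound on the width, perfectness of
bimodules, and Hochschild homology. It does not affect tensor products
over $A$. Hence there is an essential system over $\QQ$.

Now $\QQ$ is the filtered colimit of the ring spectra $\mathbb S[1/n]$.
Lemma~\ref{lem:descent} gives $\mathbf A$ and
$\mathbf K_0\to\cdots\to\mathbf K_s$ over some $R=\mathbb S[1/n]$. Since
$R\otimes_{\mathbb S}R\simeq R$, we have
$\HH^R(\mathbf A;\mathbf K_i)\simeq\THH(\mathbf A;\mathbf K_i)$. Choose a
prime $p>6r^2\gamma$ not dividing $n$. Then
$\bar A=\mathbf A\otimes_{\mathbb S}\Fp$ and
$\bar K_i=\mathbf K_i\otimes_{\mathbb S}\Fp$ form a system over $\Fp$.

The cyclic bar construction is symmetric monoidal, so there are
equivalences of $\THH(\Fp)$-modules
\[
\THH(\bar A;\bar K_i)\simeq\THH(\Fp)\otimes_{\mathbb S}
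\THH(\mathbf A;\mathbf K_i),
\]
natural in $\mathbf K_i$. Theorem~\ref{thm:lawson} therefore gives natural
equivalences
\[
P(\bar K_i)^{tC_p}\simeq\Fp^{tC_p}\otimes_{\mathbb S}
\THH(\mathbf A;\mathbf K_i).
\]
By Lemma~\ref{lem:descent}(i), the identity of the nonzero spectrum
$\Fp^{tC_p}[d]$ factors through
$P(\bar K_0)^{tC_p}\to P(\bar K_s)^{tC_p}$. This morphism is zero by
Proposition~\ref{prop:vanishing}, a contradiction.
\end{proof}

\subsection{Approximation by perfect bimodules}
The length $s$ in \eqref{eq:constants} depends only on $w,b,r,u$. We can
therefore fix it before choosing any approximation of $Q$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $A$ have width at most $w$, and let $f:K\to Q$ be nonzero on
Hochschild homology. Suppose that the inequality fails for some $r$.
Choose integers $u$ and $b\ge0$ with
\[
\sup K^{\otimes r}\le u,\quad \inf Q^{\otimes r}>u+6w,\quad
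-b\le\inf K\le\sup K\le b,\quad -b\le\inf Q-4w.
\]
We construct a system with these constants, such that $K_0=K$ and $f$
factors through $K_0\to K_s$.

Suppose that $f$ has been factored as $K_0\to K_i\to Q$. By
Lemma~\ref{lem:approx}, the morphism $K_i^{\otimes r}\to Q^{\otimes r}$
factors through a perfect bimodule $L_i$ with $\inf L_i>u+2w$. Write $Q$
as a filtered colimit of perfect bimodules $K'$ under $K_i$. Then
$Q^{\otimes r}$ is the colimit of the $(K')^{\otimes r}$. Since $L_i$ is
compact, $L_i\to Q^{\otimes r}$ lifts to some $(K')^{\otimes r}$. Since
$K_i^{\otimes r}$ is compact, we can choose $K'$ so that the composite
\[
K_i^{\otimes r}\longrightarrow L_i\longrightarrow(K')^{\otimes r}
\]
is the $r$th tensor power of $K_i\to K'$. By Lemma~\ref{lem:approx} again,
$K'\to Q$ factors through a perfect bimodule $K_{i+1}$ with
$\inf K_{i+1}\ge-b$. Let $\phi_i$ be the composite $K_i\to K'\to K_{i+1}$.
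Then $\phi_i^{\otimes r}$ factors through $L_i$, and $f$ factors through
$K_0\to K_{i+1}$.

After $s$ steps we have a system. It is essential because $f$ is nonzero
on Hochschild homology. This contradicts Proposition~\ref{prop:nosystem}.
\end{proof}

\section{The Serre bound and Calabi--Yau hearts}\label{sec:main}
In this section $\C=\per A\ne0$ is smooth and proper over $k$, and $\H$ is
the heart of a bounded t-structure on $\C$. We keep the notation of
Section~\ref{sec:defect}.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\delta=\delta(\H)$ and $a=a(\H)$. Finiteness and the lower bound are
Propositions~\ref{prop:witness} and~\ref{prop:lower}. Take $f:A\to M$ as in
Proposition~\ref{prop:witness}, and set
\[
Q=A^!\otimes_AM,\qquad f'=1\otimes f:A^!\longrightarrow Q.
\]
Under \eqref{eq:duality}, the map induced by $f'$ on Hochschild homology
sends the identity of $A$ to $f$. Hence it is nonzero.

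By \eqref{eq:shift} and passage to filtered colimits,
$\Phi_{A^!}(\D^{\ge0})\subseteq\D^{\ge a}$. Thus
$\Phi_Q=\Phi_M\circ\Phi_{A^!}$ maps $\D^{\ge0}$ into $\D^{\ge\delta+a}$. As
a right module, $Q^{\otimes r}=\Phi_Q^r(A)$, and $A\in\D^{\ge-c}$. By
\eqref{eq:compare},
\[
\inf Q^{\otimes r}\ge r(\delta+a)-2c\qquad(r\ge1).
\]
In particular, $\inf Q>-\infty$. Theorem~\ref{thm:C} applies to $f'$ and
gives
\[
r(\delta+a)-2c\le\sup(A^!)^{\otimes r}+6w\qquad(r\ge1).
\]
Dividing by $r$ and using \eqref{eq:sdim}, we obtain
$\delta+a\le\Sdim\C$. If $a>\Sdim\C-1$, then $\delta=0$, and $\H$ is
faithful by Proposition~\ref{prop:faithful}.
\end{proof}

To apply the theorem, we bound the Serre dimension using any convenient
bounded $t$-structure.

\begin{lemma}\label{lem:sdim}
If $\Se^\ell(\C^{\ge0})\subseteq\C^{\ge-j}$ for some integers $\ell\ge1$
and $j$, then $\Sdim\C\le j/\ell$.
\end{lemma}
\begin{proof}
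Choose $c'$ with $\Se^\rho A\in\C^{\ge-c'}$ for $0\le\rho<\ell$. Then
$\Se^{i\ell+\rho}A\in\C^{\ge-ij-c'}$ for $i\ge0$. By \eqref{eq:compare},
$-\inf(DA)^{\otimes(i\ell+\rho)}\le ij+c'+c$. Now use \eqref{eq:sdim}.
\end{proof}

\begin{theorem}\label{thm:exact}
If $\Se[-n]$ is $t$-exact for some integer $n$, then $\H$ is faithful. In
particular, Theorem~\ref{thm:A} holds.
\end{theorem}
\begin{proof}
Right $t$-exactness gives $a(\H)\ge n$. Left $t$-exactness and
Lemma~\ref{lem:sdim} give $\Sdim\C\le n$. Apply Theorem~\ref{thm:B}. If
$\Se\simeq[n]$, the hypothesis holds for every $t$-structure.
\end{proof}

\begin{corollary}\label{cor:cy}
Suppose that $\Se\simeq[n]$.
\begin{enumerate}
\item For $X,Y\in\H$, the Yoneda extension groups satisfy
$\Ext^i_\H(X,Y)\simeq D\Ext^{n-i}_\H(Y,X)$.
\item Let $\C'$ be another smooth proper Calabi--Yau category over $k$. If
some bounded heart in $\C'$ is equivalent to $\H$ as an abelian category,
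then $\C'$ and $\C$ are triangle equivalent.
\item For every torsion pair in $\H$, all realization functors of the
alternating HRS tilts of \cite[Definition~2.2]{HH} are equivalences.
\end{enumerate}
\end{corollary}
\begin{proof}
Assertions (i) and (ii) follow from $\Db(\H)\simeq\C$. The defect is
invariant under triangle equivalences, so every bounded heart in $\Db(\H)$
has defect zero. By Proposition~\ref{prop:faithful}, such a heart is
faithful, and its derived category is again triangle equivalent to $\C$.
Induction on the number of tilts gives (iii).
\end{proof}

\begin{corollary}\label{cor:variety}
Let $X$ be a smooth projective variety over $k$, and let $\U$ be the aisle
of a bounded $t$-structure on $\Db(\coh X)$ with heart $\H$. If
$\U\otimes\omega_X\subseteq\U[-j]$, then $\delta(\H)\le j$. In particular,
$\H$ is faithful if $\U\otimes\omega_X\subseteq\U$.
\end{corollary}
\begin{proof}
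Put $n=\dim X$, so that $\Se=-\otimes\omega_X[n]$. Lemma~\ref{lem:sdim},
applied to the standard $t$-structure, gives $\Sdim\Db(\coh X)\le n$. The
hypothesis gives $a(\H)\ge n-j$.
\end{proof}

A stability condition $\sigma$ with slicing $\mathcal P$ \cite{Br} is
\emph{Serre-invariant} if $\Se\sigma$ lies in the
$\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$-orbit of $\sigma$. The next
statement treats such stability conditions on all smooth proper fractional
Calabi--Yau categories; compare \cite{LLPZ,LPZ} for particular Kuznetsov
components.

\begin{corollary}\label{cor:fractional}
Suppose that $\Se^\ell\simeq[m]$ for some $\ell\ge1$, and put
$\U=\C^{\le0}$. If $\Se\U$ is comparable under inclusion with every shift
of $\U$, then $\H$ is faithful. In particular, every heart
$\mathcal P((\theta,\theta+1])$ of a Serre-invariant stability condition on
$\C$ is faithful.
\end{corollary}
\begin{proof}
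Put $a=a(\H)$. Since $\Se\U\not\subseteq\U[a+1]$, comparability gives
$\U[a+1]\subsetneq\Se\U$. Iterating this inclusion yields
\[
\U[\ell(a+1)]\subsetneq\Se^\ell\U=\U[m].
\]
Thus $m<\ell(a+1)$. By Lemma~\ref{lem:sdim}, $\Sdim\C\le m/\ell<a+1$, and
Theorem~\ref{thm:B} applies. For a Serre-invariant stability condition and
$\U=\mathcal P(>\theta)$, both $\Se\U$ and the shifts of $\U$ have the form
$\mathcal P(>\theta')$. These subcategories are totally ordered by
inclusion.
\end{proof}

\section{Hearts of arbitrary defect}\label{sec:examples}
We construct hearts that attain the bounds in Theorem~\ref{thm:B}. Let $X$
be a smooth projective variety of dimension $n$, and let $\C_X$ be the
bounded derived category of the abelian category of morphisms in $\coh X$.
It is the tensor product of $\Db(\coh X)$ with the derived category of the
quiver of type $A_2$, so it is smooth and proper. We write its objects as
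morphisms $G=(G_1\xrightarrow{\psi}G_2)$ of complexes. Its Serre functor is
the tensor product of the two Serre functors:
\begin{equation}\label{eq:rotation}
\Se G\simeq(G_2\to\operatorname{cone}\psi)\otimes\omega_X[n],\qquad
\Se^3G\simeq G\otimes\omega_X^{\otimes3}[3n+1].
\end{equation}
Lemma~\ref{lem:sdim}, applied to the standard $t$-structure, gives
$\Sdim\C_X\le n+\frac13$.

For $m\ge0$, put
\[
\C_X^{\le0}=\{G:\sup G_1\le-m,\ \sup G_2\le0\},\qquad
\C_X^{\ge0}=\{G:\inf G_1\ge-m,\ \inf G_2\ge0\},
\]
where $\inf$ and $\sup$ now refer to cohomology sheaves. The complex
$\RHom(G,G')$ is the fiber of
\[
\RHom(G_1,G'_1)\oplus\RHom(G_2,G'_2)\longrightarrow\RHom(G_1,G'_2),
\]
so $\Hom(\C_X^{\le0},\C_X^{\ge1})=0$. The objects
$(\tau^{\le-m}G_1\to\tau^{\le0}G_2)$ provide truncations. We obtain a
bounded $t$-structure, whose heart we denote by $\H_m$.

\begin{proposition}\label{prop:example}
One has $\delta(\H_m)=m$ and $a(\H_m)=n-m$. In particular,
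$\delta(\H_m)+a(\H_m)=\lfloor\Sdim\C_X\rfloor$, and this sum is zero when
$X$ is a point.
\end{proposition}
\begin{proof}
By \eqref{eq:rotation}, $\Se(\C_X^{\le0})\subseteq\C_X^{\le m-n}$. Hence
$a(\H_m)\ge n-m$.

Suppose that $m\ge1$, and consider
$Y=(\OO_X\xrightarrow{1}\OO_X)\in\C_X^{\ge0}$. Its zeroth cohomology in
$\H_m$ is $(0\to\OO_X)$. If $G\in\C_X^{\le m-1}$, then $\sup G_1\le-1$. The
second component of any morphism $Y\to G$ factors through $G_1$, so it is
zero on the zeroth cohomology sheaf. Thus no such morphism is a
monomorphism on $H^0_{\H_m}$, and $\delta(\H_m)\ge m$. This inequality
also holds for $m=0$.

Theorem~\ref{thm:B} now gives
$n\le\delta(\H_m)+a(\H_m)\le\Sdim\C_X\le n+\frac13$. All the assertions
follow.
\end{proof}

For $1\le m\le n$, the aisle of $\H_m$ is closed under $\Se$, but $\H_m$ is
not faithful. Thus the condition $a(\H)>\Sdim\C-1$ in Theorem~\ref{thm:B}
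cannot be replaced by $a(\H)\ge0$. This already occurs for an HRS tilt.

\begin{example}
Take $X=\mathbb P^1$ and $m=1$. Put $E=\OO\oplus\OO(1)$ and
\[
T=(E[1]\xrightarrow{1}E[1])\oplus(0\to E(2)).
\]
For $G\in\C_X$, one has
\[
\RHom(T,G)\simeq\RHom(E[1],G_1)\oplus\RHom(E(2),G_2).
\]
Since $E$ is a tilting bundle and $\Hom(E(2),E)=0$, the object $T$ is
tilting. The algebra $\Lambda=\End(T)$ is triangular with two Kronecker
algebras on the diagonal, so it has four simple modules and finite global
dimension. For $G\in\H_1$, the displayed complex has cohomology only in
degrees $0$ and $1$. Hence $\H_1[1]$ is the HRS tilt of $\mod\Lambda$ at a
torsion pair \cite[Lemma~1.1.2]{Po}. Its aisle is closed under the Serre
functor, and its defect is one. By \cite[Theorem~4.8]{HH}, the first HRS
ideal of this torsion pair is nonzero.
\end{example}

\begin{remark}
Smoothness cannot be omitted from Theorem~\ref{thm:A}. Let $n\ge2$, and
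consider the dg modules with finite-dimensional total cohomology over
$k[x]$, where $x$ has degree $1-n$ and the differential is zero. Their
derived category is proper and $n$-Calabi--Yau. Its standard $t$-structure
is bounded, with heart $\mod k$. Since $\Hom(k,k[n])\ne0$, this heart is
not faithful.
\end{remark}

\end{document}
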